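\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,textwidth=6.18in,textheight=8.92in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks,unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cmd}{cmd}
\newcommand{\dtimes}{\otimes^{\mathbb L}}
\newcommand{\fm}{\mathfrak m}
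\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dR}{\mathrm d}

\begin{document}
\title[Quillen's conjecture in characteristic zero]{Quillen's finiteness
conjecture for graded Cohen--Macaulay rings in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quillen conjectured that a cotangent complex of finite flat dimension
has flat dimension at most two. Sch\"urg has proved this in positive
residue characteristic. We consider characteristic zero. For every
quotient $A\to A/I$ of a Noetherian local $\mathbb Q$-algebra with
perfect cotangent complex, we show that the Euler characteristic of
Andr\'e--Quillen homology is at least the grade of $I$, and that
Quillen's bound holds exactly when the two numbers agree. We deduce
the conjecture for graded homomorphisms that are bijective in degree
zero and have Cohen--Macaulay source. This includes all homomorphisms
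of finite-dimensional connected graded algebras. For ungraded maps,
the bound propagates from one point to its connected component. The
proof relates Koszul homology to the Borel--Moore homology of an
affine cone attached to the difference algebra.
\end{abstract}
\maketitle
\raggedbottom

\section{Introduction}\label{sec:intro}

Consider a homomorphism $A\to B$ of Noetherian rings that is
essentially of finite type. Quillen \cite{quillen} made two
predictions about its cotangent complex $L_{B/A}$.

\medskip
\noindent\textbf{Conjecture I.}
When $\fd_BL_{B/A}$ and $\fd_AB$ are both finite, the homomorphism is
locally complete intersection.

\medskip
\noindent\textbf{Conjecture II.}
When $\fd_BL_{B/A}$ is finite, it is at most two.

\medskip
Conjecture I is a theorem of Avramov and Halperin \cite{AH} in
characteristic zero and of Avramov \cite{avramov} in general. Briggs
and Iyengar \cite{BI} showed that the vanishing of a single
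Andr\'e--Quillen functor suffices. Conjecture II holds for complete
intersection sources \cite{avramov} and for algebra retracts
\cite{AI}. Turner \cite{turner} obtained it for Cohen--Macaulay
sources in characteristic two, and Sch\"urg \cite{schurg} has now
proved it whenever the residue characteristic is positive. The last
two proofs use homotopy operations that have no counterpart over
$\mathbb Q$.

We prove a version of Turner's theorem in characteristic zero
(Theorem~\ref{thm:main}).

\begin{maintheorem}
Let $A\to B$ be a homomorphism of Noetherian $\mathbb N$-graded
$\mathbb Q$-algebras that is bijective in degree zero. If $A$ is
Cohen--Macaulay, then
\[
 \fd_BL_{B/A}<\infty\quad\Longrightarrow\quad\fd_BL_{B/A}\leq2.
\]
\end{maintheorem}

Combined with \cite{schurg}, this gives the same statement with no
condition on the characteristic (Corollary~\ref{cor:all}).

The Main Theorem follows from a criterion that needs neither a
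grading nor the Cohen--Macaulay property
(Theorem~\ref{thm:criterion}). Let $(A,\fm,k)$ be a Noetherian local
ring with $\operatorname{char}k=0$, and let $S=A/I$ be a quotient with
$\fd_SL_{S/A}<\infty$. Put
\[
 e_n=\dim_kH_n(k\dtimes_SL_{S/A}),\qquad
 \chi=\sum_{n\geq1}(-1)^{n+1}e_n .
\]
Then $\grade I=\depth A-\depth S$, and
\begin{equation}\label{eq:intro}
 \chi-\grade I\in\{0,2,4,\dots\},\qquad
 \chi=\grade I\iff\fd_SL_{S/A}\leq2 .
\end{equation}
For graded rings, the integer $\chi-\grade I$ is the difference of the
Cohen--Macaulay defects of $A$ and $S$
(Theorem~\ref{thm:graded}). For arbitrary rings it is locally constant
on $\Spec S$. Hence it is enough to check Conjecture II at one point
of each connected component (Proposition~\ref{prop:one-point}).

We do not prove Conjecture II for all rings of characteristic zero,
nor for all ungraded Cohen--Macaulay rings. By \eqref{eq:intro}, the
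remaining case is equivalent to the inequality $\chi\leq\grade I$.

The proof starts from the two algebras used in \cite{schurg}. These
are the derived quotient $R$, which is the Koszul complex on
generators of $I$, and the difference algebra $D=k\dtimes_RS$. In
positive characteristic, boundedness of $R$ forces the cotangent
complex of $D$ into degree two. This is false over $\mathbb Q$: if $R$
is exterior on a class of degree three, then $L_{k/R}=k[4]$. We show
that boundedness still forces an inequality, and we determine when
equality holds.

The algebra $D$ has a model with $a$ odd and $b$ even generators. Let
$h$ be the top degree of $H(R)$. Then $\chi-\grade I=h-(b-a)$. We
compare $h$ with $b-a$ in three steps.

First, we form the complex $P$ of polyvector fields on a model of $S$
over $R$, with the divergence added to its differential. It is
filtered by the number of vector fields. Since $S$ is discrete, a
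homology class of degree $-j$ needs at most $j$ vector fields. This is
the content of Section~\ref{sec:polyvector}.

Second, we conjugate the differential of $P$ by an exponential. This
identifies $P$, up to quasi-isomorphism, with $R\otimes_kE$, where $E$
is a twisted de Rham complex depending only on $D$. In
Section~\ref{sec:dwork} we show that $E$ computes the Borel--Moore
homology of an affine cone $Z$. The fundamental class of $Z$ has
degree $-h$ in $P$ and needs at least $b-a$ vector fields. Therefore
$h\geq b-a$.

Third, suppose that $h=b-a$. The leading term of the fundamental class
then supplies $h$ derivations of $D$ of degree $-2$. We use them to
show that adjoining $h$ variables of degree two to $R$ already
resolves $S$. Section~\ref{sec:criterion} contains this argument, and
Section~\ref{sec:graded} applies the criterion to graded rings.

\subsection{Notation and conventions}\label{subsec:notation}

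Degrees are homological, and dg algebras are graded-commutative. For a
graded set $V$, we write $R[V]$ for the free graded-commutative
$R$-algebra on $V$. For $v\in V$, the left partial derivative
$\partial_v$ is the graded derivation that sends $v$ to $1$ and kills
$R$ and the other variables. A derivation $\theta$ that kills $R$
equals $\sum_v\theta(v)\partial_v$. Commutators are graded, and an
element is identified with left multiplication by it.

For a local ring $A$ we put $\cmd A=\dim A-\depth A$.

Let $(A,\fm,k)$ be a Noetherian local ring with
$\operatorname{char}k=0$, and let $S=A/I$ with $I\subseteq\fm$. A
\emph{minimal model} of $S$ is a quasi-isomorphism of dg $A$-algebras
$T=A[X]\to S$ such that $X=\bigsqcup_{n\geq1}X_n$, each $X_n$ is a
finite set of variables of degree $n$, and
$d(X)\subseteq\fm T+(X)^2$. Minimal models exist
\cite[\S7.2]{ifr}. In characteristic zero, $S\otimes_T\Omega_{T/A}$
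represents $L_{S/A}$ \cite[Theorem~9.5]{quillen}. Every minimal model
therefore satisfies
\begin{equation}\label{eq:model}
 |X_n|=e_n,\qquad \fd_SL_{S/A}=\sup\{n:X_n\neq\emptyset\}.
\end{equation}

In Sections~\ref{sec:polyvector}--\ref{sec:criterion} we assume that
$X$ is finite. Except in the statement of
Theorem~\ref{thm:criterion}, we also assume that $A$ is complete, and
we fix a coefficient field $k\subseteq A$. Set
\[
 R=A[X_1],\qquad V=\bigsqcup_{n\geq2}X_n,\qquad
 \fn=(\fm,X_1)\subseteq R,\qquad D=T/\fn T=k[V].
\]
Thus $R$ is the Koszul complex on $e_1$ generators of $I$, and
$T=R[V]$. We denote the odd elements of $V$ by $x_1,\dots,x_a$ and the
even ones by $y_1,\dots,y_b$. Put $h=\max\{i:H_i(R)\neq0\}$. Since
$h=e_1-\grade I$ \cite[Theorem~1.6.17]{BH}, we have
\begin{equation}\label{eq:defect}
 \chi-\grade I=h-(b-a).
\end{equation}

\subsection*{Related work}

The passage from $A\to S$ to $R\to S$ and to the difference algebra is
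due to Sch\"urg \cite{schurg}.

Maps with $\fd_SL_{S/A}\leq2$ are the quasi-complete intersections
studied by Avramov, Henriques and \c{S}ega \cite{AHS}. For these maps
the equalities $\chi=\grade I=\depth A-\depth S$ are known
\cite[Lemma~1.2 and Theorem~4.1]{AHS}. The Hilbert series computation
in Section~\ref{sec:graded} is the one they use for such maps. The new
points are the depth formula for every perfect cotangent complex, the
inequality $\chi\geq\grade I$, and the converse implication in
\eqref{eq:intro}.

Several tools come from other subjects. The complex $P$ is an
algebraic form of the complex of integral forms of Bernstein and
Leites \cite{BL}, written in the Batalin--Vilkovisky manner
\cite{schwarz}. The comparison of $E$ with local cohomology is a known
property of Dwork cohomology \cite{DMSS}; we include a short proof.
Formula~\eqref{eq:formal-dimension} is a relative analogue of
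Halperin's formula for the dimension of an elliptic space
\cite{halperin}. Lemma~\ref{lem:bounded} adapts the idea of the
mapping theorem of F\'elix and Halperin \cite{FH}.

\section{The polyvector filtration}\label{sec:polyvector}

In this section we construct the complex $P$ and bound its homology
using the discreteness of $S$.

For each $v\in V$, introduce a variable $v^*$ of degree $1-|v|$. Thus
$x_i^*$ is even, $y_j^*$ is odd, and all starred variables have
negative degree. Put
\[
 P=R[V,V^*],\qquad \Delta=\sum_{v\in V}\partial_v\partial_{v^*}.
\]
Let $d_R$ be the derivation of $P$ that extends the differential of
$R$ and kills $V$ and $V^*$. The partial derivatives graded-commute
with each other and with $d_R$. Each $\partial_v\partial_{v^*}$ is odd
and has square zero. Hence $\delta_0=d_R+\Delta$ is an $A$-linear
operator of degree $-1$ with $\delta_0^2=0$.

For $u\in P$ of degree zero, the Leibniz rule gives
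\begin{equation}\label{eq:commutator}
 [\Delta,u]=\Delta(u)+\sum_{v}(\partial_{v^*}u)\,\partial_v
                     +\sum_{v}(\partial_vu)\,\partial_{v^*}.
\end{equation}
No signs appear, because one of $v$ and $v^*$ is even. We define
\[
 \delta_u=\delta_0+[\delta_0,u]+\tfrac12\bigl[[\delta_0,u],u\bigr].
\]
Formally, this is the conjugate $e^{-u}\delta_0e^u$. The differential
of $T$ is recorded by the degree-zero element
\[
 w=\sum_{v\in V}v^*\,dv .
\]

\begin{lemma}\label{lem:conjugation}
Let $u,n\in P$ have degree zero.
\begin{enumerate}
\item We have $\delta_u^2=0$.
\item If $n$ is nilpotent in $P/\fm^tP$, then
$\delta_{u+n}=e^{-n}\delta_ue^{n}$ on $P/\fm^tP$.
\item We have $\delta_w=\delta'+\Delta$, where $\delta'$ is the
derivation of $P$ with $\delta'|_T=d$ and $\delta'(v^*)=\partial_vw$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the algebra of operators generated by multiplications, by
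$d_R$, and by the partial derivatives. The map $[-,u]$ is a locally
nilpotent derivation of this algebra, so its exponential is an
automorphism. This automorphism sends $\delta_0$ to $\delta_u$, since
$\delta_0$ has order at most two. This proves (1).

The derivations $[-,u]$ and $[-,n]$ commute. When $n$ is nilpotent,
the exponential of $[-,n]$ is conjugation by $e^n$. This proves (2).

For (3), note that $\partial_{v^*}w=dv$. Moreover $\partial_v(dv)=0$
for degree reasons, so $\Delta(w)=0$. By \eqref{eq:commutator},
$[\Delta,w]$ is the derivation $\delta'-d_R$, and
\[
 \bigl[[\delta_0,w],w\bigr]=2\sum_v(dv)\,\partial_vw .
\]
It follows that
\[
 \delta_w-\delta'-\Delta=d_R(w)+\sum_v(dv)\,\partial_vw
 =\sum_v\pm\,v^*\,d(dv)=0.\qedhere
\]
\end{proof}

From now on, $P$ carries the differential $\delta_w$ unless another
one is specified.

\begin{definition}
The \emph{polyvector filtration} $G_0\subseteq G_1\subseteq\cdots$ of
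$P$ is defined as follows: $G_j$ is the $T$-span of the monomials in
$V^*$ with at most $j$ factors. We put $G_j=0$ for $j<0$ and
$\gr_j=G_j/G_{j-1}$.
\end{definition}

The derivation $\delta'$ preserves the number of starred factors, and
$\Delta$ lowers it by one. Thus each $G_j$ is a subcomplex, and the
differential of $\gr_j$ is $\delta'$. Each $G_j$ is a bounded below
complex of finite free $A$-modules, and $G_0=T$.

\begin{proposition}\label{prop:filtration}
Let $j\geq0$.
\begin{enumerate}
\item We have $H_i(\gr_j)=0$ for $i>-j$. A cycle of degree $-j$ in
$\gr_j$ is a boundary if the coefficients of all monomials
$y_{i_1}^*\cdots y_{i_j}^*$ with $y_{i_1},\dots,y_{i_j}\in X_2$ lie
in $I$.
\item The map $H_i(G_j)\to H_i(P)$ is bijective for $i\geq-j$.
\end{enumerate}
In particular, each $H_i(P)$ is a finite $A$-module, $H_i(P)=0$ for
$i>0$, and $H_0(P)\cong S$.
\end{proposition}

\begin{proof}
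The dg $T$-module $\gr_j$ has a finite basis, consisting of the
monomials with $j$ starred factors. It is semifree, because $T$ is
nonnegatively graded. Hence $\gr_j\to S\otimes_T\gr_j$ is a
quasi-isomorphism. The target vanishes in degrees above $-j$. In
degree $-j$ it is the free $S$-module on the monomials listed in (1),
whose coefficients in $\gr_j$ lie in $T_0=A$. This proves (1).

By (1) and a passage to the colimit, $H_i(P/G_j)=0$ for $i\geq-j$.
The long exact sequence gives (2), and the last assertions follow.
\end{proof}

\section{The Dwork complex of the difference algebra}\label{sec:dwork}

We next isolate the part of $w$ that is not topologically nilpotent,
and compute the homology of the corresponding differential.

Let $f_i\in k[y_1,\dots,y_b]$ be the image of $dx_i$ modulo
$(\fn,x_1,\dots,x_a)$. It is homogeneous of positive degree
$|x_i|-1$. Hence the common zero locus
\[
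 Z=\{f_1=\dots=f_a=0\}\subseteq\mathbb A_k^b
\]
contains the origin. Let $q$ be its codimension, and put
\[
 w_0=\sum_{i=1}^ax_i^*f_i,\qquad
 h_0=\sum_{j=1}^b(|y_j|-1)-\sum_{i=1}^a|x_i| .
\]
The element $w_0$ involves none of the variables $x_i$ and $y_j^*$,
and $d_Rw_0=0$. By \eqref{eq:commutator}, we therefore have
$(P,\delta_{w_0})=R\otimes_kE$. Here $E=k[V,V^*]$ has the differential
$\delta_x+\delta_y$, where
\[
 \delta_x=\sum_{i=1}^a(\partial_{x_i^*}+f_i)\,\partial_{x_i},\qquad
 \delta_y=\sum_{j=1}^b(\partial_{y_j}+\partial_{y_j}w_0)\,\partial_{y_j^*}.
\]

For a monomial of $E$, let $\alpha$ be the number of factors $x_i$,
and let $\beta$ be the number of factors $y_j^*$. Then $E$ is a double
complex: $\delta_x$ lowers $\alpha$ by one and $\delta_y$ lowers
$\beta$ by one. We call $\alpha+\beta$ the \emph{length} of the
monomial. The homology of $E$ is graded by degree and by length.

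\begin{proposition}\label{prop:dwork}
The complex $E$ has the following properties.
\begin{enumerate}
\item The homology of $(E,\delta_x)$ vanishes for $\alpha>a-q$.
\item The space $H(E)$ is finite-dimensional. Its top nonzero degree
is $-h_0-2q$, and the classes of this degree have length $a+b-2q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $t_i=x_i^*$ and $\mathcal O=k[y_1,\dots,y_b]$, and let $\Omega$
be the algebra of polynomial differential forms in the coordinates $y$
and $t$. There is a unique $\mathcal O[t]$-linear isomorphism
$E\to\Omega$ that sends $x_1\cdots x_ay_1^*\cdots y_b^*$ to $1$, turns
$\partial_{x_i}$ into $\dR t_i\wedge-$, and turns $\partial_{y_j^*}$
into $\dR y_j\wedge-$. It sends elements of length $a+b-p$ to
$p$-forms. It identifies the differential of $E$ with
$\dR+\dR w_0\wedge-$.

We first compare this complex with local cohomology. For $f=f_i$ and
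$t=t_i$, consider the two-term cochain complexes
\[
 C_i=\bigl(\mathcal O[t]\xrightarrow{\ \partial_t+f\ }\mathcal O[t]\bigr),
 \qquad
 \check C_i=\bigl(\mathcal O\longrightarrow\mathcal O[1/f]\bigr).
\]
Define an $\mathcal O$-linear map $C_i\to\check C_i$ by setting $t=0$
on the first term and by $t^m\mapsto(-1)^mm!\,f^{-m-1}$ on the second.
Direct substitution shows that this is a chain map. It also shows that
the map carries the connection $\dR_y+t\,\dR f$ to $\dR_y$.

The map is a quasi-isomorphism. For $f=0$ this is clear. For $f\neq0$,
both differentials are injective. Filter the cokernels by degree in
$t$ and by pole order, respectively. The map induces isomorphisms on
the graded pieces, each of which is $\mathcal O/(f)$.

All terms are flat over $\mathcal O$. Thus $\bigotimes_iC_i$ is
quasi-isomorphic to the \v Cech complex $\bigotimes_i\check C_i$,
whose cohomology is $H^*_Z(\mathcal O)$. The complex $(E,\delta_x)$ is
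a direct sum of copies of $\bigotimes_iC_i$, with cohomological degree
$a-\alpha$. Since $H^i_Z(\mathcal O)=0$ for $i<q$, this proves (1).

Passing to de Rham complexes in the variables $y$ gives
\[
 H^p(\Omega,\dR+\dR w_0)\cong H^p_Z(\mathbb A^b,\Omega^\bullet).
\]
Both sides commute with extension of the ground field. The $f_i$ are
defined over a finitely generated field, so we may compute the
dimensions over $\mathbb C$. There the right side is the Borel--Moore
homology group $H^{\mathrm{BM}}_{2b-p}(Z(\mathbb C),\mathbb C)$
\cite[Chapter~IV, \S1]{hartshorne}. These groups are
finite-dimensional and vanish for $p<2q$. For $p=2q$, the fundamental
classes of the components of codimension $q$ form a basis, so the
group is nonzero.

It remains to convert form degree into homological degree. Give $y_j$
and $\dR y_j$ the weight $|y_j|$, and give $t_i$ and $\dR t_i$ the
weight $1-|x_i|$. Then $w_0$ has weight zero. Let $\iota$ be
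contraction with the corresponding Euler vector field. By Cartan's
formula, $[\dR+\dR w_0,\iota]$ is multiplication by the weight. Hence
all cohomology has weight zero.

A count on monomials shows that an element of $E$ corresponding to a
$p$-form of weight $m$ has degree $m-h_0-p$. Thus $H^p$ lies in degree
$-h_0-p$, and (2) follows.
\end{proof}

The next statement says that a top class of $E$ cannot be represented
with few vector fields.

\begin{proposition}\label{prop:functional}
Let $\sigma\in E$ be a cycle of degree $-h_0-2q$ and length $a+b-2q$
that is not a boundary. There is a linear form $\lambda\colon E\to k$,
supported in the degree of $\sigma$, with the following properties:
$\lambda(\sigma)=1$, and $\lambda$ vanishes on all boundaries and on
all monomials with $\beta-\alpha<b-a$.
\end{proposition}

\begin{proof}
The boundaries and these monomials span subspaces that are graded by
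degree and by length. It therefore suffices to prove the following
claim. A cycle $\eta$ of length $a+b-2q$ is a boundary if all its
monomials satisfy $\beta-\alpha<b-a$.

At this length, the inequality is equivalent to $\alpha>a-q$. Let
$\eta'$ be the component of $\eta$ with the smallest value of
$\alpha$. Then $\delta_x\eta'=0$. By Proposition~\ref{prop:dwork}(1),
we have $\eta'=\delta_x\zeta$, where $\zeta$ has the next value of
$\alpha$. Subtracting $(\delta_x+\delta_y)\zeta$ from $\eta$ increases
the smallest value of $\alpha$ that occurs. Since $\alpha\leq a$, we
reach zero after finitely many steps.
\end{proof}

\section{A numerical criterion}\label{sec:criterion}

We now compare the differentials $\delta_w$ and $\delta_{w_0}$. The
polyvector filtration gives an upper bound for the number of vector
fields needed to represent the top class of $E$, and
Proposition~\ref{prop:functional} gives a lower bound.

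\begin{proposition}\label{prop:untwisting}
There is an isomorphism of graded $A$-modules
$H(P)\cong H(R)\otimes_kH(E)$. Moreover,
\begin{equation}\label{eq:formal-dimension}
 h=h_0+2q\qquad\text{and}\qquad H_h(R)\cong S .
\end{equation}
There is also a surjective $A$-linear map
$\ell\colon H_{-h}(P)\to S$ that vanishes on the image of
$H_{-h}(G_j)$ for every $j<b-a$.
\end{proposition}

\begin{proof}
Let $\widehat P=\varprojlim_tP/\fm^tP$, formed in each degree. As the
union of the complexes $G_j$, the complex $P$ is K-flat over $A$.
Hence $\widehat P$ computes the derived $\fm$-adic completion of $P$.
Over a complete Noetherian local ring, a complex whose homology
modules are finite is derived complete. For both facts see
\cite[More on Algebra, \emph{Derived completion for Noetherian
rings}]{stacks}. By Proposition~\ref{prop:filtration}, the map
$P\to\widehat P$ is therefore a quasi-isomorphism.

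Put $n=w-w_0$. This element lies in the ideal generated by $\fm$ and
the finitely many odd variables $X_1$, $x_i$, $y_j^*$. Thus $n$ is
nilpotent modulo each power of $\fm$. By
Lemma~\ref{lem:conjugation}(2), multiplication by $e^n$ is an
isomorphism of complexes
\[
 \widehat P\xrightarrow{\ \cong\ }(R\otimes_kE)^\wedge .
\]

Over $k$, the complex $E$ is homotopy equivalent to the
fin-dimensional graded space $H(E)$. The equivalence survives
completion, and $R\otimes_kH(E)$ is already complete. This gives
$H(P)\cong H(R)\otimes_kH(E)$.

Now compare top degrees, using Propositions~\ref{prop:filtration}
and~\ref{prop:dwork}. We obtain $h-h_0-2q=0$ and
$S\cong H_h(R)\otimes_kH_{-h}(E)$. Since $S$ is a cyclic module,
$H_{-h}(E)$ has dimension one. This proves
\eqref{eq:formal-dimension}.

Choose $\sigma$ and $\lambda$ as in
Proposition~\ref{prop:functional}, and let $\pi\colon R\to S$ be the
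augmentation. The map $\pi\otimes\lambda$ kills boundaries and extends
continuously to $(R\otimes_kE)^\wedge$. Define
\[
 \ell(\xi)=(\pi\otimes\lambda)(e^n\xi).
\]
The class of $P$ corresponding to $1\otimes\sigma$ is sent to $1$, so
$\ell$ is surjective.

To prove the vanishing, we may work modulo $X_1$, since $\pi$ kills
$X_1$. We claim that every monomial of $n$ then satisfies
$\beta-\alpha\leq0$. The terms $x_i^*(dx_i-f_i)$ have $\beta=0$. The
terms $y_j^*\,dy_j$ have $\beta=1$. They also have $\alpha\geq1$,
because $dy_j$ is odd and the $x_i$ are the only remaining odd
variables of $T$. This proves the claim.

The quantity $\beta-\alpha$ is additive under multiplication. For
$\xi\in G_j$, all monomials of $e^n\xi$ modulo $X_1$ thus satisfy
$\beta-\alpha\leq j$. If $j<b-a$, they are all killed by $\lambda$.
\end{proof}

The next lemma will be used in the case of equality. Note that each
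$y\in X_2$ has $dy\in R_1$, and hence is a cycle in $D$.

\begin{lemma}\label{lem:bounded}
Let $y_1,\dots,y_m$ be distinct elements of $X_2$. Suppose that $D$
has derivations $\theta_1,\dots,\theta_m$ of degree $-2$ that commute
with the differential and satisfy $\theta_i(y_j)=\delta_{ij}$. Then
the dg subalgebra $R'=R[y_1,\dots,y_m]$ of $T$ has bounded homology,
and the top degree of $H(R')$ is $h-m$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m$ be new cycles of degree two. Each $\theta_i$ is
locally nilpotent, so $\exp(u_i\theta_i)$ is an automorphism of the dg
algebra $D[u_1,\dots,u_m]$. Compose these automorphisms, apply the
augmentation $D\to k$, and rename $u_j$ as $y_j$. The result is a
homomorphism of dg algebras
\[
 \rho\colon D\longrightarrow k[y_1,\dots,y_m]=R'/\fn R'
 \qquad\text{with}\quad\rho(y_j)=y_j .
\]

Put $V'=V\setminus\{y_1,\dots,y_m\}$. Using $k\subseteq A$, lift
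$\rho$ to a homomorphism of graded $R'$-algebras
$\widetilde\rho\colon T=R'[V']\to R'$. It commutes with the
differentials modulo $\fn R'$.

Let $U=R'[v,\widetilde v:v\in V']$, with $|\widetilde v|=|v|-1$ and
with differential $v\mapsto\widetilde v\mapsto0$. There are
homomorphisms of dg $R'$-algebras
\[
 \begin{aligned}
 U&\longrightarrow T,& v&\longmapsto v,&\widetilde v&\longmapsto dv,\\
 r\colon U&\longrightarrow R',& v&\longmapsto\widetilde\rho(v),&
 \widetilde v&\longmapsto d\widetilde\rho(v).
 \end{aligned}
\]
Let $J$ be the kernel of the first. It is generated by the elements
$\widehat v=\widetilde v-dv$, where $dv\in R'[V']$ denotes the
differential in $T$. As a graded algebra, $U$ is free over $T$ on the
$\widehat v$. Hence each $J^j/J^{j+1}$ is a semifree dg $T$-module of
finite rank, and so it has bounded homology. Moreover,
\[
 r(\widehat v)=d\widetilde\rho(v)-\widetilde\rho(dv)\in\fn R' .
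\]

Let $C$ be the Koszul complex on generators of $\fm$. For large $t$,
the subcomplex $\bigoplus_i\fm^{t-i}C_i$ is acyclic
\cite[Lemma~4.1.6]{ifr}. The quotient $\overline C$ is
quasi-isomorphic to $C$ and is killed by $\fm^t$. For large $N$ we
have $\fn^N\subseteq\fm^tR$, and hence $r(J^N)\subseteq\fm^tR'$.
Therefore $\overline C\otimes_AR'$ is a retract of
$\overline C\otimes_AU/J^N$.

The complexes $R'$ and $J^j/J^{j+1}$ are bounded below and consist of
free $A$-modules. So we may replace $\overline C$ by $C$ when
computing homology. It follows that $\overline C\otimes_AU/J^N$ has
bounded homology, and then so does $C\otimes_AR'$. By Nakayama's
lemma, $H_i(R')\neq0$ implies $H_i(C\otimes_AR')\neq0$. Thus $H(R')$
is bounded.

Finally, put $R^{(j)}=R[y_1,\dots,y_j]$. In characteristic zero, the
sequence
\[
 0\longrightarrow R^{(j-1)}\longrightarrow R^{(j)}
 \xrightarrow{\ \partial_{y_j}\ }R^{(j)}[2]\longrightarrow0
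\]
is exact. If $H(R^{(j)})$ is bounded with top degree $s$, the long
exact sequence shows that $H(R^{(j-1)})$ is bounded with top degree
$s+1$. Descending induction on $j$ gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $(A,\fm,k)$ be a Noetherian local ring with
$\operatorname{char}k=0$. Let $S=A/I$, with $I\subseteq\fm$, satisfy
$\fd_SL_{S/A}<\infty$.
\begin{enumerate}
\item We have $\grade I=\depth A-\depth S$. Moreover,
$\grade I_\fp=\grade I$ for every prime $\fp\supseteq I$.
\item The integer $\chi-\grade I$ is even and nonnegative.
\item We have $\chi=\grade I$ if and only if $\fd_SL_{S/A}\leq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:formal-dimension} applied to the completion, the top
Koszul homology module of $I$ has annihilator $I$. It therefore
remains nonzero at every prime containing $I$. This gives the second
assertion of (1). The other assertions are unchanged by completion, so
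we assume that $A$ is complete.

We next reduce to $\depth S=0$. Choose a maximal $S$-regular sequence
$z_1,\dots,z_s$ in $\fm$, and put $I'=I+(z_1,\dots,z_s)$. Adjoining to
$T$ variables of degree one with these boundaries gives a minimal
model of $A/I'$. This changes neither $V$ nor $D$. By
\eqref{eq:formal-dimension}, it does not change $h$. Hence
$\grade I'=\grade I+s$, and $\chi$ also increases by $s$. The numbers
$e_n$ for $n\geq2$ are unchanged. Thus it suffices to treat $I'$, and
we may assume that $\depth S=0$.

Let $\mathbf g$ be a maximal $A$-regular sequence in $I$. By
\cite[Theorem~1.6.16]{BH},
\[
 S\cong H_h(R)\cong\Hom_A(S,A/(\mathbf g)).
\]
So $A/(\mathbf g)$ contains a copy of $k$, and
$\depth A=\grade I$. This completes (1).

By Proposition~\ref{prop:filtration}(2), every class in $H_{-h}(P)$
comes from $G_h$. Since $\ell\neq0$,
Proposition~\ref{prop:untwisting} gives $h\geq b-a$. Also
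$h\equiv h_0\equiv b-a\pmod2$. Now (2) follows from
\eqref{eq:defect}.

If $\fd_SL_{S/A}\leq2$, then $V=X_2$. Hence $a=q=0$ and $h=h_0=b$,
which proves one direction of (3).

Conversely, suppose that $h=b-a$. If $h=0$, then $R$ is a minimal
model of $S$ and we are done. So assume that $h\geq1$. Choose a cycle
$\xi\in G_h$ of degree $-h$ with $\ell(\xi)=1$. Let $\xi_h$ be its
component with exactly $h$ starred factors, so that $\delta'\xi_h=0$.

We claim that there are $y_1,\dots,y_h\in X_2$, after renumbering,
such that the coefficient of $y_1^*\cdots y_h^*$ in $\xi_h$ is a unit.
Suppose instead that all such coefficients lie in $\fm$. Choose
$z\in A$ whose image in $S$ is a nonzero socle element. By
Proposition~\ref{prop:filtration}(1), the element $z\xi_h$ is a
boundary in $\gr_h$. Then $z\xi$ is homologous to a cycle in
$G_{h-1}$. As $h-1<b-a$, this gives $z=\ell(z\xi)=0$ in $S$, a
contradiction.

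Now reduce modulo $\fn$, keeping the same notation. Thus $\xi_h$ is a
$\delta'$-cycle in $k[V,V^*]$. For $y\in X_2$ we have
$\partial_{y^*}w=dy=0$, so $\partial_{y^*}$ graded-commutes with
$\delta'$. For $1\leq i\leq h$, the element
\[
 \tau_i=\Bigl(\prod_{1\leq j\leq h,\ j\neq i}\partial_{y_j^*}\Bigr)\xi_h
\]
is therefore a $\delta'$-cycle. It has degree $-1$ and is linear in
$V^*$. Write
\[
 \tau_i=\sum_{v\in V}(-1)^{|v|}v^*\,\theta_i(v).
\]
This defines a derivation $\theta_i$ of $D$ of degree $-2$. From
$\delta'(v^*)=\partial_vw$ one computes
\[
 \delta'\tau_i=\sum_{v\in V}v^*\bigl(\theta_i(dv)-d\theta_i(v)\bigr).
\]
Hence $\theta_i$ commutes with $d$.

For $j\leq h$, the scalar $\theta_i(y_j)=\partial_{y_j^*}\tau_i$ is
zero when $j\neq i$. It is nonzero when $j=i$, by the claim. After
rescaling, we have $\theta_i(y_j)=\delta_{ij}$.

By Lemma~\ref{lem:bounded}, the homology of $R[y_1,\dots,y_h]$ is
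concentrated in degree zero. This algebra is therefore a minimal model
of $S$. It has no variables of degree greater than two, so
\eqref{eq:model} gives $\fd_SL_{S/A}\leq2$.
\end{proof}

\section{Quillen's conjecture for graded rings}\label{sec:graded}

\subsection{Cohen--Macaulay defects}

We first treat graded rings whose part of degree zero is Artinian
local. For such a ring, dimension, depth and $\cmd$ refer to the
localization at the homogeneous maximal ideal. We call the internal
degree the \emph{weight}, to distinguish it from the homological
degree.

\begin{theorem}\label{thm:graded}
Let $A\to B$ be a homomorphism of Noetherian $\mathbb N$-graded
$\mathbb Q$-algebras. Suppose that $A_0\to B_0$ is an isomorphism of
Artinian local rings and that $\fd_BL_{B/A}<\infty$. Then
$\cmd A-\cmd B$ is even and nonnegative. It is zero if and only if
$\fd_BL_{B/A}\leq2$.
\end{theorem}

\begin{proof}
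Adjoining finitely many variables of positive weight to $A$ makes the
map surjective. This changes neither $\cmd A$ nor Andr\'e--Quillen
homology in degrees at least two. So assume that $B=A/I$, with $I$
generated in positive weights.

Construct a model $A[X]\to B$ by adjoining, at each step, a minimal
set of homogeneous variables. Each variable $v$ has a positive weight
$\operatorname{wt}(v)$. Localizing at the homogeneous maximal ideal
gives a minimal model. Hence $X$ is finite, and the global and local
flat dimensions of $L_{B/A}$ agree.

In each weight, $A[X]$ is a finite complex of $A_0$-modules of finite
length. Taking Euler characteristics gives an identity of Hilbert
series,
\[
 \operatorname{Hilb}_B(t)=\operatorname{Hilb}_A(t)\,
 \frac{\prod_{|v|\text{ odd}}(1-t^{\operatorname{wt}(v)})}
      {\prod_{|v|\text{ even}}(1-t^{\operatorname{wt}(v)})}.
\]
Comparing the orders of the poles at $t=1$, we find
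\begin{equation}\label{eq:hilbert}
 \chi=\dim A-\dim B .
\end{equation}
By Theorem~\ref{thm:criterion}(1), it follows that
$\chi-\grade I=\cmd A-\cmd B$. Parts (2) and (3) of the same theorem
finish the proof.
\end{proof}

\subsection{Passage from one point to the whole spectrum}

The following statement needs no grading.

\begin{proposition}\label{prop:one-point}
Let $A\to B$ be a homomorphism of Noetherian $\mathbb Q$-algebras that
is essentially of finite type, with $\fd_BL_{B/A}<\infty$. Suppose
that each connected component of $\Spec B$ contains a prime $\fq$ with
$\fd_{B_\fq}L_{B_\fq/A}\leq2$. Then $\fd_BL_{B/A}\leq2$.
\end{proposition}

\begin{proof}
Replacing $A$ by a localization of a polynomial ring over $A$, we may
assume that $B=A/I$. The complex $L_{B/A}$ is perfect, so its rank is
locally constant. Thus the invariant $\chi(\fq)$ of
$A_\fq\to B_\fq$ is constant on connected components of $\Spec B$.

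By Theorem~\ref{thm:criterion}(1), the number $\grade I_\fq$ is
constant on irreducible components, and hence on connected components.
By Theorem~\ref{thm:criterion}(3), the difference
$\chi(\fq)-\grade I_\fq$ vanishes at one point of each connected
component. So it vanishes everywhere. A second application of
Theorem~\ref{thm:criterion}(3) gives the bound at every prime.
\end{proof}

For example, by \cite{avramov} the local hypothesis holds at $\fq$
when $A$ is a complete intersection at the prime below $\fq$. It also
holds when $B_\fq$ has finite flat dimension over $A$.

We can now prove the Main Theorem, in a slightly stronger form.

\begin{theorem}\label{thm:main}
Let $A\to B$ be a homomorphism of Noetherian $\mathbb N$-graded
$\mathbb Q$-algebras that is bijective in degree zero. Suppose that
$\cmd A_\fp\leq1$ for all $\fp\in\Spec A$. If $\fd_BL_{B/A}$ is
finite, then it is at most two.
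\end{theorem}

\begin{proof}
The algebra $B$ is finitely generated over $B_0$, and hence over $A$.
Let $\fp_0$ be a minimal prime of $B_0$, and localize both rings at
$B_0\setminus\fp_0$. Theorem~\ref{thm:graded} applies to the localized
map. The even nonnegative integer $\cmd A-\cmd B$ is at most one, so
it is zero. Thus the cotangent complex has flat dimension at most two
at the prime $\fp_0+B_{>0}$.

Every minimal prime of $B$ is homogeneous. It is therefore contained
in $\fq_0+B_{>0}$ for some $\fq_0\in\Spec B_0$, and this ideal
contains $\fp_0+B_{>0}$ for some minimal prime $\fp_0$. Hence every
connected component of $\Spec B$ contains a prime of the form just
treated. Now apply Proposition~\ref{prop:one-point}.
\end{proof}

\begin{corollary}\label{cor:all}
Theorem~\ref{thm:main} holds without the assumption that the rings
contain $\mathbb Q$.
\end{corollary}

\begin{proof}
The complex $L_{B/A}$ is perfect, and the bound can be checked at each
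prime of $B$. At primes of residue characteristic zero, apply
Theorem~\ref{thm:main} to $A\otimes\mathbb Q\to B\otimes\mathbb Q$. At
the other primes, use \cite[Corollary~5.4]{schurg}. It states that a
perfect cotangent complex of a local homomorphism of Noetherian rings
with positive residue characteristic has Tor-amplitude in $[0,2]$.
\end{proof}

Over a field, the Cohen--Macaulay condition is needed at only one
point. The next result applies, for instance, to any nonempty closed
subscheme of a smooth projective variety, whatever the depth of the
homogeneous coordinate ring.

\begin{corollary}\label{cor:projective}
Let $k$ be a field of characteristic zero, and let $A$ be an
equidimensional Noetherian $\mathbb N$-graded algebra with $A_0=k$.
Let $B=A/I$ for a proper homogeneous ideal $I$. Suppose that $A_\fp$
is Cohen--Macaulay for some minimal prime $\fp$ of $I$ with
$\dim A/\fp=\dim B$. If $\fd_BL_{B/A}$ is finite, then it is at most
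two.
\end{corollary}

\begin{proof}
The prime $\fp$ lies in the homogeneous maximal ideal. By
Theorem~\ref{thm:criterion}(1), equidimensionality, and
\eqref{eq:hilbert},
\[
 \grade I=\grade I_\fp=\dim A_\fp=\dim A-\dim B=\chi .
\]
Theorem~\ref{thm:criterion}(3) gives the bound at the homogeneous
maximal ideal, and hence everywhere.
\end{proof}

\begin{remark}
The grading is used only to obtain \eqref{eq:hilbert}. For a quotient
$S=A/I$ of a Cohen--Macaulay local $\mathbb Q$-algebra, we have
$\grade I=\dim A-\dim S$. By Theorem~\ref{thm:criterion},
Conjecture II for such a quotient is therefore equivalent to
\eqref{eq:hilbert}. The theorem proves the inequality
$\chi\geq\dim A-\dim S$. Our method does not give the reverse
inequality in the absence of a grading.
\end{remark}

\end{document}
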